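\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathscr B}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{The Kadomtsev--Petviashvili Limit for Internal Waves\\ in a Continuously Stratified Rotating Fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study long internal waves governed by the three-dimensional inhomogeneous Euler equations. For every smooth, strictly stable stratification and every vertical mode, we prove that well-prepared solutions exist on the full dispersive time scale. They converge to the KP-II equation or, under weak rotation, to the rotation-modified KP and Ostrovsky equations. No viscosity, diffusivity, analyticity or Boussinesq approximation is used. The proof rests on an operator form of the conservation of wave action, and on an expansion to all orders that includes the wake shed into the other vertical modes.
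\end{abstract}

\section{Introduction}
An ideal incompressible fluid of variable density between two horizontal plates obeys
\begin{equation}\label{euler}
\begin{cases}
\p_t\varrho+U\cdot\nabla\varrho=0,\\
\varrho(\p_tU+U\cdot\nabla U+fe_3\times U+ge_3)+\nabla p=0,\\
\dv U=0,\qquad U_3|_{z=0,1}=0.
\end{cases}
\end{equation}
The unknowns are the density $\varrho$, the velocity $U$ and the pressure $p$, which depend on $t$ and $(x,y,z)$ with $0<z<1$. The constants $g>0$ and $f$ are gravity and the Coriolis parameter. We fix a state of rest with density $\rho\in C^\infty([0,1])$ such that
\[
\rho>0,\qquad n:=-g\rho'>0\qquad\text{on }[0,1].
\]
We also fix a vertical mode, that is, a speed $c>0$ and a function $\phi\not\equiv0$ with
\begin{equation}\label{mode}
c^2(\rho\phi')'+n\phi=0,\qquad\phi(0)=\phi(1)=0.
\end{equation}

Let $f=\ep^2f_0$ with $f_0\in\R$ fixed and $\ep$ small. According to a classical formal calculation, the surfaces of constant density can be displaced by $\ep^2A(T,X,Y)\phi(z)$, where
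\begin{equation}\label{scale}
X=\ep(x-ct),\qquad Y=\ep^2y,\qquad T=\ep^3t,
\end{equation}
provided that
\begin{equation}\label{KP}
\p_TA+\alpha A\p_XA+\beta\p_X^3A+\frac c2\p_X^{-1}\Big(\p_Y^2-\frac{f_0^2}{c^2}\Big)A=0,
\end{equation}
with
\[
\alpha=\frac{3c\int_0^1\rho\phi'^3}{2\int_0^1\rho\phi'^2},\qquad
\beta=\frac{c\int_0^1\rho\phi^2}{2\int_0^1\rho\phi'^2}.
\]
For $f_0=0$ this is the KP-II equation \cite{KP}, whose one-dimensional version was obtained in this setting by Benney \cite{Be}. For $f_0\ne0$ it is Grimshaw's rotation-modified KP equation \cite{Gr}, and its solutions independent of $Y$ satisfy the Ostrovsky equation \cite{Os}. These are standard models of oceanic internal waves; see \cite{HM}.

For surface waves the KP limit was justified by Lannes and Saut \cite{LS} and by Alvarez-Samaniego and Lannes \cite{AL}, and weak rotation was studied by Melinand \cite{Me}. For two homogeneous layers, long wave limits have been justified with the help of surface tension; see \cite{Pa}. Much less is known for a continuous stratification. Desjardins, Lannes and Saut \cite{DLS} reach times that, in our units, are of order $\ep^{-2}$, for a uniform stratification in the Boussinesq approximation. Fradin \cite{Fr} treats general stratifications up to times of order $\ep^{-1}$. Bianchini and Duch\^ene \cite{BD} justify the hydrostatic limit after adding a diffusive term. The dynamics of \eqref{KP} only appears at times of order $\ep^{-3}$, and we know of no justification of \eqref{KP} from \eqref{euler}. We give one here for well-prepared data.

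Section 2 contains the formal derivation, the remainder system and the main theorem. Section 3 constructs approximate solutions of arbitrary order, and Section 4 estimates the remainder. The abstract wave action estimate is proved in Appendix A.

The variable $X$ ranges over $\R$, and $Y$ over $\mathbb Y$, which is either $\R$ or a circle. The corresponding slab in $(x,y,z)$ is denoted by $\Omega$. A subscript $h$ marks horizontal components, and $v^\perp=(-v_2,v_1)$. Constants $C$ never depend on $\ep$.

\section{Formal derivation and the main results}
\subsection{The scaled system}
Let $z=r+\eta(t,x,y,r)$ be the surface on which $\varrho=\rho(r)$, and let $u(t,x,y,r)$ be the horizontal velocity on it. Put $D=\p_t+u\cdot\nabla_h$, so that the vertical velocity is $D\eta$. The vertical momentum equation determines $p+g\rho\eta$ up to a function $m_0(t,x,y)$, and \eqref{euler} becomes
\begin{subequations}\label{iso}
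\begin{gather}
\p_t\eta_r+\nabla_h\cdot((1+\eta_r)u)=0,\qquad\eta|_{r=0,1}=0,\label{iso-a}\\
Du+fu^\perp+D^2\eta\,\nabla_h\eta+\frac1\rho\nabla_h\Big\{m_0+\int_r^1\big(n\eta+\rho(1+\eta_r)D^2\eta\big)\Big\}=0.\label{iso-b}
\end{gather}
\end{subequations}
In the variables \eqref{scale} we take as unknown $V=(\zeta,v_1,v_2)$, where
\begin{equation}\label{unk}
\eta=\ep^2\zeta,\qquad u=\ep^2\tilde v,\qquad\tilde v=v+\ep^2v^\flat,\qquad v^\flat=-\int_0^1\zeta_rv\,dr.
\end{equation}
Write $\nabla_\ep=(\p_X,\ep\p_Y)$, $\mathcal D_0=\ep^2\p_T-c\p_X$ and $\mathcal D=\mathcal D_0+\ep^2\tilde v\cdot\nabla_\ep$. Since $\int_0^1(1+\ep^2\zeta_r)\tilde v=\int_0^1v$, the upper plate imposes the linear constraint $\nabla_\ep\cdot\int_0^1v=0$.

Let $P_\ep$ be the orthogonal projection in $L^2(\R\times\mathbb Y)^2$ onto the kernel of $\nabla_\ep\cdot$, and set
\[
Pv=v-\frac{\int_0^1v}{\rho\int_0^1\rho^{-1}},\qquad\mathbf P=P+P_\ep(1-P),\qquad
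\mathcal H\zeta=P\Big(\frac1\rho\int_r^1n\zeta\Big).
\]
On triples $V$, the projections $P$ and $\mathbf P$ leave the first component unchanged. The constraint reads $\mathbf PV=V$, and the kernel of $\mathbf P$ consists of the fields $\rho^{-1}\nabla_\ep m_0$. Integrating \eqref{iso-a} from $0$ to $r$ and applying $\mathbf P$ to \eqref{iso-b}, we arrive at the equivalent system
\begin{equation}\label{E}
\mathcal E(V):=\mathcal L_0V+\mathcal N(V)=0,\qquad\mathbf PV=V.
\end{equation}
Its linear hydrostatic part is $\mathcal L_0=\p_T+\ep^{-2}(\mathcal C-c)\p_X+\ep^{-1}\mathcal S$, with
\begin{align*}
\mathcal CV&=\Big(\int_0^rPv_1,\ \mathcal H\zeta,\ 0\Big),\\
\mathcal SV&=\Big(\p_Y\int_0^rPv_2,\ -f_0Pv_2,\ \p_Y\mathcal H\zeta+f_0Pv_1\Big).
\end{align*}
The other terms are $\mathcal N=\mathbf P(\mathcal N_0,\mathcal N_h)$, where
\begin{align*}
\mathcal N_0&=\nabla_\ep\cdot\Big(\int_0^r\zeta_rv+(r+\ep^2\zeta)v^\flat\Big),\\
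\mathcal N_h&=\mathcal D_0v^\flat+\ep f_0(v^\flat)^\perp+\tilde v\cdot\nabla_\ep\tilde v+\ep^2\mathcal D^2\zeta\,\nabla_\ep\zeta+\frac1\rho\nabla_\ep\int_r^1\rho(1+\ep^2\zeta_r)\mathcal D^2\zeta.
\end{align*}
Note that $\mathcal N_0$ vanishes at $r=0,1$. Counting $\ep\p_T$ as an operator of size one, we have
\begin{equation}\label{N}
\mathcal N(V)=\mathbf P\{\mathsf D\p_X^3V+\mathsf Q(V,\p_XV)\}+\ep\mathcal R(V).
\end{equation}
Here $\mathcal R$ is polynomial, $\mathsf DV=(0,c^2\rho^{-1}\int_r^1\rho\zeta,0)$, and $\mathsf Q$ is the bilinear map on functions of $r$ defined by
\[
\mathsf Q(V,\p_XV)=\Big(\p_X\Big(\int_0^r\zeta_rv_1+rv_1^\flat\Big),\ -c\p_Xv^\flat+v_1\p_Xv\Big).
\]

\subsection{Formal derivation of the KP equation}
We equip $\mathcal X=H_0^1(0,1)\times H^1(0,1)^2$ with the equivalent norm
\[
\|V\|_{\mathcal X}^2=\int_0^1\Big(\rho\zeta_r^2+\frac{|(\rho v)_r|^2}{n}\Big)dr+\Big|\int_0^1v\,dr\Big|^2.
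\]
From $(\rho\mathcal H\zeta)_r=-n\zeta$ and $(\rho Pv)_r=(\rho v)_r$ we get
\[
\langle\mathcal CV,\bar V\rangle_{\mathcal X}=-\int_0^1\big((\rho v_1)_r\bar\zeta+\zeta(\rho\bar v_1)_r\big)dr
\qquad\text{for }\bar V=(\bar\zeta,\bar v).
\]
Thus $\mathcal C$ is self-adjoint, and in the same way $\mathcal S$ is skew-adjoint on $L^2(\R\times\mathbb Y;\mathcal X)$. Moreover $\mathcal C$ gains one derivative in $r$, so it is compact. Put
\[
R=(\phi,c\phi',0),\quad R_-=(\phi,-c\phi',0),\quad R_0=(0,0,c\phi'),\quad\p_\pm=\p_Y\pm f_0/c.
\]
By \eqref{mode}, the kernel of $\mathcal C-c$ is spanned by $R$. Let $\Pi$ be the orthogonal projection onto it. Then $\mathcal C-c$ is invertible on $\ker\Pi$. The identity $cV=\mathcal CV-(\mathcal C-c)V$ shows that the inverse is bounded in every $H^k(0,1)$, $k\ge1$, and preserves the range of $P$. We also have
\begin{equation}\label{id}
\begin{aligned}
(\mathcal C-c)R_0&=-cR_0,&\mathcal S(AR)&=c\,\p_+A\,R_0,\\
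(\mathcal C-c)R_-&=-2cR_-,&\mathcal S(BR_0)&=\tfrac c2\p_-B\,R+\tfrac c2\p_+B\,R_-.
\end{aligned}
\end{equation}

With $\sigma_0=\int_0^1\phi'^2$, one computes
\begin{gather*}
\mathsf Q(R,R)=\Big(2c\int_0^r(\phi'^2-\sigma_0),\ 2c^2\sigma_0+c^2\phi'^2,\ 0\Big),\\
\langle V,R\rangle_{\mathcal X}=\int_0^1\rho\phi'\Big(\zeta_r+\frac{v_1}c\Big)dr.
\end{gather*}
Hence $\Pi\mathsf Q(R,R)=\alpha R$, $\Pi\mathsf DR=\beta R$ and $\Pi P=\Pi$. So there are smooth profiles $R_j=PR_j$ such that
\begin{equation}\label{R12}
(\mathcal C-c)R_1=\alpha R-P\mathsf Q(R,R),\qquad(\mathcal C-c)R_2=\beta R-P\mathsf DR.
\end{equation}
Now insert into \eqref{E} the expansion
\begin{equation}\label{formal}
V=AR+\ep B_1R_0+\ep^2\Big(\tfrac14B_2R_-+\tfrac12A^2R_1+\p_X^2A\,R_2\Big).
\end{equation}

\noindent\emph{Terms of order $\ep^{-1}$.} By \eqref{id} they cancel if $\p_XB_1=\p_+A$.

\noindent\emph{Terms of order $\ep^0$.} The part orthogonal to $R$ cancels if $\p_XB_2=\p_+B_1$. The coefficient of $R$ is $\p_TA+\alpha A\p_XA+\beta\p_X^3A+\frac c2\p_-B_1$. Setting it equal to zero gives \eqref{KP}.

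\medskip
The linear part of \eqref{KP} generates a unitary group on every $H^k(\R\times\mathbb Y)$. We call $A\in C(I;H^\infty)$ a \emph{smooth solution} on an open interval $I\ni0$ if it satisfies the corresponding Duhamel formula and $A(0)$ is the $X$-derivative of a Schwartz function. Such solutions exist locally by the energy method. For $f_0=0$ and $\mathbb Y=\R$ one may take $I=\R$, because KP-II is globally well posed in $H^k(\R^2)$ for all $k\ge0$ \cite{Bo}.

All derivatives of $A^2$ are integrable. Duhamel's formula therefore shows that $\mathcal A=\p_X^{-1}A$ satisfies
\begin{equation}\label{low}
|\widehat{\mathcal A}(T,k)|\le C_j(1+|k|)^{-j}\qquad\text{for all }j,
\end{equation}
locally uniformly in $T$. In particular $\p_TA\in C(I;H^\infty)$. From now on we fix a smooth solution and a positive time $T_0\in I$, and we set $t_\ep=T_0\ep^{-3}$.

\subsection{Remainder system}
To a pair $(\eta,u)$ satisfying \eqref{iso-a} we associate the fields $\varrho^a=\rho(r)$ and $U^a=(u,D\eta)$ at the point $(x,y,r+\eta)$. They satisfy the first and third lines of \eqref{euler} exactly. The next statement is proved in Section 3.

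\begin{proposition}\label{P1}
Let $s\ge3$ and $K\ge1$ be integers. There are an integer $M\ge K$ and functions $\eta_0^\ep\in H^\infty(\Omega)$, vanishing at $r=0,1$, with the following property for small $\ep$. Let $\eta_0$ vanish at $r=0,1$ and satisfy $\|\eta_0-\eta_0^\ep\|_{H^M}\le\ep^M$. Then there is a pair $(\eta,u)$ on $[0,t_\ep]$ with $\eta(0)=\eta_0$ that solves \eqref{iso-a} exactly and \eqref{iso-b} with a right-hand side $\mathbf e$, and
\begin{align}
|\p_{t,x,y}^\gamma\p_r^j(\eta,u)|&\le C\ep^{2+|\gamma|},&&|\gamma|\le4,\ j\le1,\label{A1}\\
\|\p_{t,x,y,r}^\gamma(\eta,u)\|_{L^2\cap L^\infty}&\le C\ep^{-|\gamma|},&&|\gamma|\le s+5,\label{A2}\\
\|\mathbf e\|_{H^{s+1}}&\le C\ep^K,\label{A3}\\
\|(\eta,u)-\ep^2AR\|_{L^q}+\|D\eta\|_{L^q}&\le C\ep^{5/2-3/q},&&2\le q\le\infty.\label{A4}
\end{align}
If $U_0^\ep$ denotes the field $U^a(0)$ obtained for $\eta_0=\eta_0^\ep$, then in general $\|U^a(0)-U_0^\ep\|_{H^s}\le C\ep^K$.
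\end{proposition}

We write the remainder in Lagrangian variables, where the Euler equations lose no derivative \cite{EM}. For $a=(a_h,r)\in\Omega$ let
\[
\dot\Phi_h=u(t,\Phi_h,r),\qquad\Phi_h(0,a)=a_h,\qquad\Phi_3=r+\eta(t,\Phi_h,r).
\]
Dots are time derivatives at fixed $a$. From here on, $\nabla$, $\dv$ and $\curl$ act in $a$ on Lagrangian quantities. Define
\begin{gather*}
F=\nabla\Phi,\qquad J=\det F=1+\p_r\eta_0,\qquad\mathbf g=\ddot\Phi+fe_3\times\dot\Phi+ge_3,\\
G=\rho F^TF,\qquad G_1=\rho F^T(2\dot F+fe_3\times F),\qquad\Gamma=F^T\mathbf g.
\end{gather*}
The approximate momentum equation says that $\rho\Gamma$ equals $\mathbf r$ up to a gradient, where $\mathbf r=\rho F^T(\mathbf e(t,\Phi_h,r),0)$.

\begin{proposition}\label{P2}
Let $\xi=Fd$, and suppose that $\Psi=\Phi+\xi$ is a diffeomorphism of $\overline\Omega$. Then $\varrho=\rho\circ\Psi^{-1}$ and $U=\dot\Psi\circ\Psi^{-1}$ solve \eqref{euler} if
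\begin{equation}\label{rem}
\begin{cases}
\mathscr Ld+\nabla q=h(d),\\
\dv(Jd+k(d))=0,\qquad d_3|_{r=0,1}=0,
\end{cases}
\end{equation}
for some $q$, where
\begin{align*}
\mathscr Ld&=G\ddot d+G_1\dot d-\rho'd_3\Gamma,\\
h(d)&=-\mathbf r-(\curl\mathbf r)\times d-\rho(\nabla\xi)^T(\ddot\xi+fe_3\times\dot\xi),\\
k(d)&=\int_0^1\big(\operatorname{cof}(F+\tau\nabla\xi)-\operatorname{cof}F\big)^T\xi\,d\tau.
\end{align*}
If $d_3$ vanishes on the plates, so does $k_3(d)$.
\end{proposition}
\begin{proof}
We must check that $\det\nabla\Psi=J$ and that $\rho(\nabla\Psi)^T(\ddot\Psi+fe_3\times\dot\Psi+ge_3)$ is a gradient. Piola's identity gives
\begin{equation}\label{piola}
\det\nabla\Psi-J=\dv(Jd+k(d)).
\end{equation}
Next,
\[
\ddot\xi+fe_3\times\dot\xi=F\ddot d+2\dot F\dot d+fe_3\times F\dot d+d\cdot\nabla\mathbf g,
\]
and
\begin{align*}
\rho F^T(d\cdot\nabla\mathbf g)+\rho(\nabla\xi)^T\mathbf g&=\rho\,d\cdot\nabla\Gamma+\rho(\nabla d)^T\Gamma\\
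&=\nabla(\rho\Gamma\cdot d)+(\curl\mathbf r)\times d-\rho'd_3\Gamma.
\end{align*}
These identities give the first assertion. The third component of $\operatorname{cof}(F+\tau\nabla\xi)^T\xi$ is the determinant of $\p_1(\Phi+\tau\xi)$, $\p_2(\Phi+\tau\xi)$ and $\xi$. On the plates all three vectors are horizontal.
\end{proof}

\subsection{Main results}
We call $(\varrho_0,U_0)$ \emph{admissible} if $U_0$ is divergence free and tangent to the plates, and $\varrho_0(x,y,r+\eta_0)=\rho(r)$ for some $\eta_0$ that vanishes at $r=0,1$.

\begin{theorem}\label{T}
Let $f=\ep^2f_0$, let $A$ be a smooth solution of \eqref{KP} on $I$, let $0<T_0\in I$, and let $s\ge3$ be an integer. There are $M,C,\ep_0>0$ and smooth admissible data, given by $(\eta_0^\ep,U_0^\ep)$, such that the following holds for $0<\ep<\ep_0$. For all admissible data with
\[
\|\eta_0-\eta_0^\ep\|_{H^M}+\|U_0-U_0^\ep\|_{H^s}\le\ep^M,
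\]
the system \eqref{euler} has a unique solution with $(\varrho-\rho,U)\in C([0,T_0\ep^{-3}];H^s(\Omega))$. On this time interval, and for $2\le q\le\infty$,
\begin{equation}\label{main}
\|\varrho-\rho+\ep^2A\phi\rho'\|_{L^q(\Omega)}+\|U-\ep^2cA\phi'e_1\|_{L^q(\Omega)}\le C\ep^{5/2-3/q}.
\end{equation}
Here $A$ is evaluated at \eqref{scale}, and $\rho$ and $\phi$ at $z$.
\end{theorem}

The wave itself has size $\ep^{2-3/q}$ in $L^q$, so the relative error is $O(\ep^{1/2})$. Neither $A$ nor $T_0$ is assumed small. Taking $\mathbb Y$ to be a circle and $A$ independent of $Y$ justifies the Ostrovsky equation. Without rotation, every square integrable KP-II wave is reached.

\begin{corollary}
Let $f_0=0$ and $\mathbb Y=\R$, and let $A\in C(\R;L^2(\R^2))$ be the solution of \eqref{KP} given by \cite{Bo} for an arbitrary datum in $L^2$. For every $T_0>0$ there are classical solutions of \eqref{euler} on $[0,T_0\ep^{-3}]$ for which the left side of \eqref{main} with $q=2$ is $o(\ep^{1/2})$, uniformly in time.
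\end{corollary}
\begin{proof}
The $X$-derivatives of Schwartz functions are dense in $L^2$, and the KP-II flow is continuous on $L^2$. So there are smooth solutions $A_j\to A$ in $C([0,T_0];L^2)$. Apply Theorem \ref{T} to $A_j$, and let $j=j(\ep)$ tend to infinity slowly enough.
\end{proof}

\begin{remark}
The data must be prepared to high order. We do not treat general data, which excite all vertical modes at leading order, and we do not claim that the rate $\ep^{1/2}$ is optimal.
\end{remark}

There are two difficulties. First, the wave carries a vertical shear of size $\ep^2$. The usual energy inequality then permits growth by $e^{C/\ep}$ on $[0,t_\ep]$, which no finite expansion can absorb. Geometrical optics suggests that the quantity to control is the wave action, that is, energy divided by intrinsic frequency \cite{BG}. Fourier weights of this kind are used for stratified Couette flow in \cite{BCD}. We define the action by functional calculus and cut off the frequency at size $\ep$, since in three dimensions there are also vortical motions of frequency zero. This reduces the growth to $\ep^{-1/2}$. A loss of a fixed power of $\ep$ is then absorbed by an accurate approximate solution, as in \cite{Gre}.

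Second, in three dimensions the other vertical modes cannot be slaved to $A$. The wave resonates with oblique waves of all the slower modes, whose speeds accumulate at zero, and so it sheds a wake. We include the wake in the expansion. For this we work in the space $\mathcal X$, on which the linear flow is unitary and the nonlinear terms lose no vertical derivative.

\section{Proof of Proposition \ref{P1}}
On a given compact time interval, let $\B$ be the class of $\ep$-dependent families $W(T,X,Y,r)$ such that
\[
\sup_{\ep,T}\|(\ep\p_T)^i(\ep\p_r)^j\p_{X,Y}^\gamma W\|_{L^2(\R\times\mathbb Y;H^1(0,1))}<\infty\qquad\text{for all }i,j,\gamma.
\]
Triples are understood to take values in $\mathcal X$. The class $\B$ is an algebra. It is stable under $\mathbf P$, under integration in $r$, and under $(\zeta,v)\mapsto\int_0^r\zeta_rv$. Hence each multilinear term of $\mathsf Q$ and $\mathcal R$ in \eqref{N} maps $\B$ into $\B$.

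We record two facts. Suppose that $W\in\B$ and $\p_XW\in\ep\B$. By the inequality $\|w\|_{L^\infty_X}^2\le2\|w\|_{L^2_X}\|\p_Xw\|_{L^2_X}$, all the above derivatives of $W$ are $O(\ep^{1/2})$ in $L^\infty_{X,Y}H^1_r$. Therefore
\begin{equation}\label{gain}
\mathsf Q(W,V),\ \mathsf Q(V,W)\in\ep^{1/2}\B\qquad\text{for all }V\in\B.
\end{equation}
Next, $P_\ep(\p_Xb,0)=-\ep P_\ep(0,\p_Yb)$ for any function $b(T,X,Y)$. By \eqref{R12} it follows that, for such functions $b_1,b_2\in\B$,
\begin{multline}\label{corr}
\ep^2\mathcal L_0(b_1R_1+b_2R_2)+\mathbf P\{\p_Xb_1\,\mathsf Q(R,R)+\p_Xb_2\,\mathsf DR\}\\
\in\p_X(\alpha b_1+\beta b_2)R+\ep\B.
\end{multline}

Choose $\tau_0>0$ with $-\tau_0\in I$. Let $A^\ep$ and $\mathcal A^\ep$ be the mollifications of $A$ and $\mathcal A$ in $T$ at scale $\ep$. On $[-\tau_0,T_0]$ we have $A^\ep,\p_TA^\ep\in\B$ and $A^\ep-A=O(\ep)$ in every $H^k$.

\begin{lemma}\label{L1}
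On $[-\tau_0,T_0]$ there is $V\in A^\ep R+\ep\B$ with $\mathbf PV=V$ and $\mathcal E(V)\in\ep^{1/2}\B$.
\end{lemma}
\begin{proof}
The mollification of $A\p_XA$ differs from $A^\ep\p_XA^\ep$ by $O(\ep)$ in every $H^k$, and the $T$-derivatives of both belong to $\B$. So $A^\ep$ solves \eqref{KP} up to an error in $\ep\B$.

Let $\chi$ be the Fourier projection onto $|k_1|\ge\ep$, where $k_1$ is dual to $X$. Define $V$ by \eqref{formal}, with $A^\ep$ in place of $A$ and
\[
B_1=\chi\p_+\mathcal A^\ep,\qquad B_2=\p_X^{-1}\p_+B_1.
\]
The bound \eqref{low} holds for each $(\ep\p_T)^i\mathcal A^\ep$. Integrating it over $|k_1|<\ep$ and over $|k_1|\ge\ep$ gives
\[
(1-\chi)\mathcal A^\ep\in\ep^{1/2}\B,\quad(1-\chi)A^\ep\in\ep^{3/2}\B,\quad B_1\in\B,\quad B_2,\ \p_TB_1\in\ep^{-1/2}\B.
\]
For $\p_TB_1$ we have also used \eqref{KP}. By \eqref{N}, \eqref{id} and \eqref{corr}, the residual $\mathcal E(V)$ equals, modulo $\ep\B$,
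\begin{multline*}
\big(c\ep^{-1}(1-\chi)\p_+A^\ep+\ep\p_TB_1\big)R_0-\tfrac c2(1-\chi)\p_-\p_+\mathcal A^\ep R\\
+\tfrac14(\ep^2\p_T+\ep\mathcal S)(B_2R_-).
\end{multline*}
Each term belongs to $\ep^{1/2}\B$.
\end{proof}

The higher corrections are obtained by inverting
\[
\mathcal LW=\mathcal L_0W+\alpha\p_X(A^\ep\Pi W)+\beta\p_X^3\Pi W.
\]

\begin{lemma}\label{L2}
Let $\mathcal G=\mathbf P\mathcal G\in\B$ on a subinterval $[T_1,T_0]$ of $[-\tau_0,T_0]$, and let $\mathcal G$ vanish near $T_1$. Then the solution of $\mathcal LW=\mathcal G$, $W(T_1)=0$, satisfies
\[
W=\mathbf PW\in\B,\qquad\p_X(1-\Pi)W\in\ep\B.
\]
\end{lemma}
\begin{proof}
The spatial terms of $\mathcal L$ with constant coefficients are skew-adjoint on $L^2(\R\times\mathbb Y;\mathcal X)$. The remaining term is a symmetric transport term. Its commutator with $(\ep\p_T)^i\p_{X,Y}^\gamma$ has order at most $i+|\gamma|$ in these derivatives and has bounded coefficients. The energy method gives a solution, which vanishes near $T_1$, and bounds all these derivatives uniformly in $L^2\mathcal X$. The function $(1-\mathbf P)W$ is annihilated by $\mathcal D_0$, so it is zero.

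Write $W=O_k(\delta)$ if all $(\ep\p_T)^i\p_{X,Y}^\gamma W$ are $O(\delta)$ in $L^\infty_TL^2_{X,Y}H_r^{k+1}$, and let $W_*=(1-\Pi)W$. We prove by induction that
\[
W=O_k(\ep^{-k}),\qquad\p_XW_*=O_k(\ep^{1-k}).
\]
The first bound is known for $k=0$. Assume it for some $k$. The equation then gives $(\mathcal C-c)\p_XW_*=O_k(\ep^{1-k})$, which implies the second bound.

Let $\mathsf J(\zeta,v)=(0,v^\perp)$. Applying $1-\Pi$ to the equation yields
\begin{multline*}
(\p_T-c\ep^{-2}\p_X+\ep^{-1}f_0\mathsf J)W_*\\
=(1-\Pi)\mathcal G-\ep^{-2}\mathcal C\p_XW_*-\ep^{-1}\{(1-\Pi)\mathcal S-f_0\mathsf J(1-\Pi)\}W.
\end{multline*}
The operators $\mathcal C$, $\Pi$ and $\mathcal S-f_0\mathsf J$ gain a derivative in $r$, so the right side is $O_{k+1}(\ep^{-k-1})$. The evolution on the left is unitary on $L^2_{X,Y}H^{k+2}_r$. Hence $W_*=O_{k+1}(\ep^{-k-1})$. Since $\Pi W=O_{k+1}(1)$, the induction closes.
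\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{P1}}]
We claim that for each $j\ge1$ there is $V=\mathbf PV$ on $[-\tau_0/j,T_0]$ with
\begin{equation}\label{ind}
V\in A^\ep R+\ep^{1/2}\B,\qquad\mathcal E(V)\in\ep^{j/2}\B.
\end{equation}
Lemma \ref{L1} is the case $j=1$. Given \eqref{ind}, let $\mathcal G$ be $-\ep^{-j/2}\mathcal E(V)$ multiplied by a cutoff that vanishes near $-\tau_0/j$ and equals one on $[-\tau_0/(j+1),T_0]$. Take $W$ from Lemma \ref{L2}, write $\Pi W=bR$, and put
\[
\widetilde W=W+\ep^2(A^\ep b\,R_1+\p_X^2b\,R_2).
\]
By \eqref{N}, \eqref{gain} and Lemma \ref{L2}, we have modulo $\ep^{1/2}\B$
\begin{align*}
\ep^{-j/2}\{\mathcal N(V+\ep^{j/2}\widetilde W)&-\mathcal N(V)\}\\
&\equiv\mathbf P\{\mathsf D\p_X^3W+\mathsf Q(A^\ep R,\p_XW)+\mathsf Q(W,\p_XA^\ep R)\}\\
&\equiv\mathbf P\{\p_X^3b\,\mathsf DR+\p_X(A^\ep b)\mathsf Q(R,R)\}.
\end{align*}
Adding $\mathcal L_0\widetilde W$ and using \eqref{corr}, we find
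\[
\mathcal E(V+\ep^{j/2}\widetilde W)\in\mathcal E(V)+\ep^{j/2}\mathcal LW+\ep^{(j+1)/2}\B.
\]
This proves \eqref{ind} for $j+1$.

Fix $j$ large, and let $(\eta^*,u^*)$ be obtained from $V$ by \eqref{unk}. For $W\in\B$, interpolation between $L^2_r$ and $H^1_r$ gives $\|\p_rW\|_{L^\infty}\le C\ep^{-1/2}$. Also $\p_t=\ep^2(\ep\p_T)-c\ep\p_X$. Thus \eqref{ind} implies \eqref{A1}, \eqref{A2} and \eqref{A4} for $(\eta^*,u^*)$.

It remains to make \eqref{iso-a} exact. Put $\eta_0^\ep=\eta^*(0)$ and
\[
\mathbf j=(1+\eta_r^*)u^*,\qquad\eta=\eta_0-\int_0^t\!\!\int_0^r\nabla_h\cdot\mathbf j,\qquad u=\frac{\mathbf j}{1+\eta_r}.
\]
Then \eqref{iso-a} holds; the boundary condition at $r=1$ follows from $\mathbf PV=V$. The difference $\eta-\eta^*$ equals $\eta_0-\eta_0^\ep$ minus the time integral of the first component of $\ep^5\mathcal E(V)$. Given any $K'$, we can therefore choose $j$ and $M$ so that the residual of $(\eta^*,u^*)$ and the difference $(\eta-\eta^*,u-u^*)$ are $O(\ep^{K'})$ in $L^2\cap L^\infty$, together with $s+7$ derivatives. For large $K'$ all the assertions follow.
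\end{proof}

\section{Proof of Theorem \ref{T}}
In this section $P\lesssim Q$ means $P\le C\ep^{-K_0}Q$ with an exponent $K_0$ that depends only on $s$. The constant $C$ may depend on $K$, but the exponent may not.

Each derivative of $\Phi_h$ in $a$ solves a linear ODE with matrix $\nabla_hu=O(\ep^3)$, whose source involves lower derivatives only. By \eqref{A2}, the quantities $F$, $F^{-1}$, $\dot F$, $\ddot F$ and $\Gamma$ are therefore $\lesssim1$ in $W^{s+1,\infty}$ on $[0,t_\ep]$. By \eqref{A3}, $\|\mathbf r\|_{H^{s+1}}\lesssim\ep^K$.

Let $\mathbb P$ be the Leray projection of $\Omega$; gradients below are elements of its kernel. We use the standard estimate
\begin{equation}\label{divcurl}
\|w\|_{H^s}\le C(\|w\|_{L^2}+\|\dv w\|_{H^{s-1}}+\|\curl w\|_{H^{s-1}}),\qquad w_3|_{r=0,1}=0,
\end{equation}
and the norm
\[
\tn d_s=\sup_{[0,t_\ep]}\|(d,\dot d,\ddot d)\|_{H^s}.
\]

\begin{proposition}\label{P3}
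Let $h\in C([0,t_\ep];H^s)$, and let $d_1\in H^s$ satisfy $\mathbb P(Jd_1)=Jd_1$. The problem
\begin{equation}\label{lin}
\mathscr Ld+\nabla q=h,\qquad\mathbb P(Jd)=Jd,\qquad d(0)=0,\quad\dot d(0)=d_1
\end{equation}
has a unique solution in $C^2([0,t_\ep];H^s)$, and
\[
\tn d_s\lesssim\|d_1\|_{H^s}+\sup_t\|h\|_{H^s}.
\]
\end{proposition}

We first prove the estimate in $L^2$. The tool is the following lemma, proved in Appendix A.

\begin{lemma}[Wave action]\label{L3}
Let $L,\Sigma,E,E_1$ be $C^1$ families of bounded operators on a Hilbert space, for $0\le t\le t_\ep$. Assume that $L^*=-L$,
\begin{equation}\label{Ldot}
\dot L=-L(\Sigma-\Sigma^*)L+LE_1+E_1^*L+E_2,
\end{equation}
and
\begin{gather*}
\|L\|\le C,\qquad\|\Sigma\|\le C\ep^2,\\
\|\dot\Sigma\|+\|E\|+\|E_1\|\le C\ep^3,\qquad\|\dot E\|+\|\dot E_1\|+\|E_2\|\le C\ep^4.
\end{gather*}
Then the propagator of $\dot Z=(L-L\Sigma+E)Z$ between any two times in $[0,t_\ep]$ has norm at most $C\ep^{-1/2}$.
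\end{lemma}

\begin{lemma}\label{L4}
Solutions of \eqref{lin} satisfy $\tn d_0\lesssim\|d_1\|_{L^2}+\sup_t\|h\|_{L^2}$.
\end{lemma}
\begin{proof}
\emph{A first order system.} We evaluate $\eta$ and $u$ at $(t,\Phi_h,r)$, so that a dot acts as $D$. Write $\mathcal O(\ep^j)$ for a function or operator bounded by $C\ep^j$ whose time derivative is bounded by $C\ep^{j+1}$. Set
\begin{gather*}
\mathsf M=\dot FF^{-1},\qquad\nu=F^{-T}e_3=\frac{(-\nabla_h\eta,1)}{1+\eta_r},\qquad
\kappa=\Big(\frac{n(1+\eta_r)}\rho\Big)^{1/2},\\
\mathbf b=\kappa\nu,\qquad\sigma=(u_r/\kappa,0).
\end{gather*}
The matrix $\mathsf M$ is the Eulerian gradient of $U^a$, and $\dot\nu=-\mathsf M^T\nu$. By \eqref{A1}, $\sigma=\mathcal O(\ep^2)$, and
\[
\mathsf M_1:=\mathsf M-\sigma\mathbf b^T,\qquad\dot\sigma,\qquad\frac{\dot\kappa}\kappa,\qquad\frac{\rho'\mathbf g}{\rho\kappa}+\mathbf b
\]
are all $\mathcal O(\ep^3)$. For $\mathbf v=F\dot d$ and $\theta=\kappa d_3$, the system \eqref{lin} gives
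\begin{equation}\label{first}
\begin{cases}
\dot\theta=\mathbf b\cdot\mathbf v+(\dot\kappa/\kappa)\theta,\\
\dot{\mathbf v}+\mathsf M\mathbf v+fe_3\times\mathbf v+(\mathbf b+\mathcal O(\ep^3))\theta=\rho^{-1}F^{-T}(h-\nabla q).
\end{cases}
\end{equation}

\emph{Removal of the constraint.} We use $L^2$ spaces with the measure $\rho J\,da$. The field $\mathbf v$ lies in the closed subspace $\mathcal K_t=J^{-1}F(t)\operatorname{Ran}\mathbb P$, to which $\rho^{-1}F^{-T}\nabla q$ is orthogonal. The orthogonal projection $\pi(t)$ onto $\mathcal K_t$ is smooth in $t$. Differentiating $\pi Fw=Fw$ for fixed $w\in J^{-1}\operatorname{Ran}\mathbb P$ gives $\dot\pi\pi=(1-\pi)\mathsf M\pi$, so $\|\dot\pi\|\le C\ep^2$.

Following Kato \cite{Ka}, solve $\dot\iota=(\dot\pi\pi-\pi\dot\pi)\iota$, with $\iota(0)$ the inclusion of $\mathcal K_0$. Then $\iota(t)$ is an isometry of $\mathcal K_0$ onto $\mathcal K_t$, and
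\[
\dot\iota=(1-\iota\iota^*)\mathsf M\iota=\mathcal O(\ep^2),\qquad\iota^*\dot\iota=0.
\]
Write $\mathbf v=\iota w$, and introduce the operators
\[
\mathsf B=\mathbf b^T\iota,\qquad\mathsf S=\iota^*\sigma,\qquad\mathsf C=f\iota^*(e_3\times\iota),\qquad\mathsf N=\iota^*\mathsf M_1\iota.
\]
Here $\mathsf S=\mathcal O(\ep^2)$ and $\dot{\mathsf S},\mathsf N=\mathcal O(\ep^3)$. The operator $\mathsf C$ is skew, with $\|\mathsf C\|\le C\ep^2$ and $\|\dot{\mathsf C}\|\le C\ep^4$. Applying $\iota^*$ to the second equation of \eqref{first} gives
\[
\dot w=-\mathsf B^*\theta-(\mathsf S\mathsf B+\mathsf C+\mathsf N)w+\mathcal O(\ep^3)\theta+\iota^*\rho^{-1}F^{-T}h.
\]
Since $\dot{\mathbf b}^T=(\dot\kappa/\kappa)\mathbf b^T-\mathbf b^T\mathsf M$, we also obtain the key identity
\begin{equation}\label{Bdot}
\dot{\mathsf B}=-\mathsf B\mathsf S\mathsf B+(\dot\kappa/\kappa)\mathsf B-\mathsf B\mathsf N.
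\end{equation}

\emph{Application of Lemma \ref{L3}.} Let $Z=(\theta,w+\mathsf S\theta)$ and
\[
L=\begin{pmatrix}0&\mathsf B\\-\mathsf B^*&-\mathsf C\end{pmatrix},\qquad
\Sigma=\begin{pmatrix}0&0\\\mathsf S&0\end{pmatrix},\qquad
E_1=\begin{pmatrix}\dot\kappa/\kappa&0\\0&-\mathsf N\end{pmatrix}.
\]
The term $\mathsf S\mathsf Bw$ cancels in the equation for $w+\mathsf S\theta$, so that
\[
\dot Z=(L-L\Sigma+E)Z+(0,\iota^*\rho^{-1}F^{-T}h),\qquad E=\mathcal O(\ep^3).
\]
If $\mathsf C=0$, then \eqref{Bdot} is exactly \eqref{Ldot} with $E_2=0$. In general, the additional terms contain either $\dot{\mathsf C}$ or a product of $\mathsf C$ with $\Sigma$, $E_1$ or their adjoints. Hence $\|E_2\|\le C\ep^4$.

Lemma \ref{L3} and Duhamel's formula now bound $Z$, and thus $\dot d$. We bound $d$ by integrating in time, and $\ddot d$ by testing \eqref{lin} against $J\ddot d$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{P3}}]
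The operator $\mathbb PJ^{-1}G$ is invertible on $H^s\cap\operatorname{Ran}\mathbb P$, by the Lax--Milgram lemma and regularity for the Neumann problem. So \eqref{lin} is a linear ODE for $Jd$ in this space, and it has a unique solution. Let $N_j$ be the part of $\tn d_s$ that involves at most $j$ derivatives in $r$, and put $N_*=\|d_1\|_{H^s}+\sup_t\|h\|_{H^s}$.

\emph{Estimate of $N_0$.} The field $J^{-1}\p_h^\gamma(Jd)$ solves \eqref{lin} with an additional source. This source contains at most $|\gamma|-1$ derivatives of $(d,\dot d,\ddot d)$, all of them horizontal. Lemma \ref{L4} and induction on $|\gamma|$ give $N_0\lesssim N_*$.

\emph{Estimate of $N_{j+1}$.} Let $\p=\p_h^\gamma\p_r^{j+1}$ have order at most $s$. Since $\dv(Jd)=0$, we have $\tn{\p d_3}_0\lesssim N_j$. Taking the curl of \eqref{lin} gives
\[
\p_r(\mathscr Ld-h)_h=\nabla_h(\mathscr Ld-h)_3.
\]
Let $G^h$ and $G_1^h$ be the horizontal $2\times2$ blocks of $G$ and $G_1$. Then $\omega=\p\dot d_h$ satisfies
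\begin{equation}\label{om}
\|G^h\dot\omega+G_1^h\omega\|_{L^2}\lesssim N_j+N_*.
\end{equation}
The vector $\mathbf t=F(\omega,0)$ is orthogonal to $\mathbf b$, so the shear drops out of $\mathsf M\mathbf t$ and
\[
|\omega\cdot\dot G^h\omega|=2\rho|\mathbf t\cdot\mathsf M_1\mathbf t|\le C\ep^3\,\omega\cdot G^h\omega.
\]
The symmetric part of $G_1$ is $\dot G$. Gronwall's inequality for $\int\omega\cdot G^h\omega\,da$ therefore gives $\|\omega\|_{L^2}\lesssim N_j+N_*$ on $[0,t_\ep]$. The same bound follows for $\p d_h$ by integration, and for $\dot\omega$ from \eqref{om}. Thus $N_{j+1}\lesssim N_j+N_*$, and the proof ends after $s$ steps.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T}}]
Take the approximate solution of Proposition \ref{P1}, with $K$ to be chosen, and put
\[
d_1=F(0)^{-1}(U_0-U^a(0))\circ\Phi(0).
\]
Then $\mathbb P(Jd_1)=Jd_1$ and $\|d_1\|_{H^s}\lesssim\ep^K$.

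Consider fields $d\in C^2([0,t_\ep];H^s)$ that are tangent to the plates and satisfy $d(0)=0$ and $\tn d_s\le1$. Set $k^\sharp(d)=J^{-1}(1-\mathbb P)k(d)$. By \eqref{piola}, $\dv k(d)$ is a sum of quadratic and cubic terms in $\nabla\xi$. Also, for any field $w$,
\[
\curl(\rho(\nabla\xi)^Tw)=\sum_i\nabla(\rho w_i)\times\nabla\xi_i.
\]
Neither expression contains second derivatives of $\xi$. Since $H^{s-1}$ is an algebra, \eqref{divcurl} yields
\begin{equation}\label{nl}
\sup_t\|\mathbb Ph(d)\|_{H^s}+\tn{k^\sharp(d)}_s\lesssim\ep^K+\tn d_s^2.
\end{equation}
For the same reason, on a ball of radius $\delta\le1$ these two maps have Lipschitz constants $\lesssim\ep^K+\delta$. Moreover $k^\sharp$ is tangent to the plates, and it vanishes at $t=0$ together with its time derivative.

Let $\bar d$ solve \eqref{lin} with source $\mathbb Ph(d)+\mathscr Lk^\sharp(d)$, and define $\mathcal Td=\bar d-k^\sharp(d)$. By Proposition \ref{P3} and \eqref{nl}, $\mathcal T$ is a contraction of the ball of radius $\ep^{2K/3}$, provided that $K$ is large in terms of $s$ and $\ep$ is small. Its fixed point solves \eqref{rem}, with $d(0)=0$ and $\dot d(0)=d_1$.

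For large $K$, both $\xi\circ\Phi^{-1}$ and $\dot\xi\circ\Phi^{-1}$ are $O(\ep^3)$ in $H^s\subset C^1$. The map $\Xi=\mathrm{id}+\xi\circ\Phi^{-1}$ preserves the plates, so it is a diffeomorphism of $\overline\Omega$, and so is $\Psi=\Xi\circ\Phi$. By Proposition \ref{P2},
\[
\varrho=\varrho^a\circ\Xi^{-1},\qquad U=(U^a+\dot\xi\circ\Phi^{-1})\circ\Xi^{-1}
\]
solve \eqref{euler} with the prescribed data, and $(\varrho-\rho,U)\in C([0,t_\ep];H^s)$. They differ from $(\varrho^a,U^a)$ by $O(\ep^3)$ in $L^2\cap L^\infty$. Since $z-r=\eta=O(\ep^2)$, the estimate \eqref{main} follows from \eqref{A4} and Taylor's formula. Finally, $\nabla\varrho$, $\nabla U$ and $\nabla p$ are bounded, so uniqueness follows from the $L^2$ energy inequality for the difference of two solutions.
\end{proof}

\appendix
\section{Proof of Lemma \ref{L3}}
We complexify the Hilbert space, with an inner product that is linear in its first argument, and set
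\[
H=-iL,\qquad\Lambda=(\ep^2+H^2)^{1/2},\qquad\Theta=\arctan(H/\ep).
\]
Then $\ep\le\Lambda\le C$, and \eqref{Ldot} becomes
\begin{equation}\label{Hdot}
\dot H=-iH(\Sigma-\Sigma^*)H+HE_1+E_1^*H-iE_2.
\end{equation}

We use double operator integrals \cite{BS}. Let $m(l,l')$ be smooth, and write it near the square of the spectrum of $H$ as $\iint\check m(a,a')e^{i(al+a'l')}da\,da'$ with $\check m$ in the Schwartz class. For a bounded operator $\mathsf K$, put
\[
m\circ\mathsf K=\iint\check m(a,a')e^{iaH}\mathsf Ke^{ia'H}da\,da'.
\]
This does not depend on the choice of $\check m$. Multiplying $m$ by $\varphi(l)$, respectively $\varphi(l')$, multiplies $m\circ\mathsf K$ by $\varphi(H)$ on the left, respectively the right. The Daletskii--Krein formula states that
\[
\frac d{dt}\varphi(H)=\frac{\varphi(l)-\varphi(l')}{l-l'}\circ\dot H.
\]

Let $\lambda=(\ep^2+l^2)^{1/2}$ and $\varsigma=l/\lambda$, and define $\lambda',\varsigma'$ from $l'$ in the same way. Put
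\[
\mu=\sqrt{\lambda\lambda'},\quad\mathsf p=\frac\mu{\lambda+\lambda'},\quad\tau=\frac\lambda{\lambda+\lambda'},\quad
\mathsf q=\frac{l+l'}{\lambda+\lambda'}=\tau\varsigma+(1-\tau)\varsigma'.
\]
Let $\mathcal M$ be the set of products of $\mathsf p$ with a fixed polynomial in $\tau$, $\varsigma$, $\varsigma'$, $\ep/\lambda$ and $\ep/\lambda'$.

\begin{lemma}\label{LA}
We have $\|\frac d{dt}\Lambda^{-1/2}\|\le C\ep^{3/2}$. For $m\in\mathcal M$,
\[
\|m\circ\mathsf K\|\le C\|\mathsf K\|,\qquad
\Big\|\frac d{dt}(m\circ\mathsf K)\Big\|\le C(\|\dot{\mathsf K}\|+\ep^2\|\mathsf K\|).
\]
\end{lemma}
\begin{proof}
By \eqref{Hdot}, $\|\Lambda^{-1/2}\dot H\Lambda^{-1/2}\|\le C\ep^2$. Since $\log\Lambda+i\Theta=\log(\ep+iH)$,
\[
\frac d{dt}(\log\Lambda+i\Theta)=i\int_0^\infty(a+\ep+iH)^{-1}\dot H(a+\ep+iH)^{-1}da.
\]
Also $\int_0^\infty\lambda|a+\ep+il|^{-2}da\le\pi/2$. The spectral theorem and the Cauchy--Schwarz inequality show that the time derivatives of $\log\Lambda$ and $\Theta$ are $O(\ep^2)$. The first bound follows from Duhamel's formula for $\exp(-\frac12\log\Lambda)$.

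We have $H\Lambda^{-1}=\sin\Theta$ and $\ep\Lambda^{-1}=\cos\Theta$. Each product $\mathsf p\tau^k$ is a Schwartz function of $\log\lambda-\log\lambda'$. Hence $m\circ\mathsf K$ is a finite sum of terms
\[
\int_\R\psi(a)\,e^{i(j\Theta+a\log\Lambda)}\,\mathsf K\,e^{i(j'\Theta-a\log\Lambda)}\,da,
\]
with integers $j,j'$ and Schwartz functions $\psi$ independent of $\ep$. The exponentials are unitary, and their time derivatives are $O(\ep^2(1+|a|))$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L3}]
Let $Z_*=\Lambda^{-1/2}Z$, so that $\|Z_*\|^2$ is the wave action. The divided difference of $1/\lambda$ is $-\mathsf q/\mu^2$. By \eqref{Hdot},
\begin{equation}\label{act}
\frac d{dt}\|Z_*\|^2=2\operatorname{Re}\langle\mathsf GZ_*,Z_*\rangle+\langle i(m_4\circ E_2)Z_*,Z_*\rangle,
\end{equation}
where $\mathsf G=-i\,m_1\circ\Sigma+m_2\circ E_1+m_3\circ E$. The four symbols are as follows; the last form of each is checked using $\lambda-\lambda'=\mathsf q(l-l')$:
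\begin{alignat*}{2}
m_1&=\mu\varsigma(1-\varsigma'\mathsf q)&&=(l-l')\,\mathsf p\tau\varsigma(\varsigma-\varsigma')+2\ep^2\mathsf p\varsigma/\lambda',\\
m_2&=-l\mathsf q/\mu&&=-(l-l')\,\mathsf p\mathsf q/\lambda'-\mathsf p\mathsf q(\varsigma+\varsigma'),\\
m_3&=\mu/\lambda&&=-(l-l')\,\mathsf p\mathsf q/\lambda+2\mathsf p,\\
m_4&=\mathsf q/\mu&&=\mathsf p(\varsigma/\lambda'+\varsigma'/\lambda).
\end{alignat*}
The first line contains the essential cancellation. The two contributions of the shear, one from $\dot Z$ and one from $\dot H$, leave only $O(\ep)$ on the diagonal $l=l'$.

Define
\[
\mathsf X=-i\big(\mathsf p\tau\varsigma(\varsigma-\varsigma')\big)\circ\Sigma-\frac{\mathsf p\mathsf q}{\lambda'}\circ E_1-\frac{\mathsf p\mathsf q}\lambda\circ E.
\]
The last two symbols here, as well as $m_4$, lie in $\ep^{-1}\mathcal M$, while $\ep^2\mathsf p\varsigma/\lambda'\in\ep\mathcal M$. Lemma \ref{LA} gives
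\[
\|\mathsf X\|\le C\ep^2,\qquad\|\dot{\mathsf X}\|+\|\mathsf G-(H\mathsf X-\mathsf XH)\|+\|m_4\circ E_2\|\le C\ep^3.
\]
It also gives $\|\dot Z_*-iHZ_*\|\le C\ep^{3/2}\|Z_*\|$. Consequently
\[
\frac d{dt}\langle\mathsf XZ_*,Z_*\rangle=-i\langle\mathsf GZ_*,Z_*\rangle+O(\ep^3)\|Z_*\|^2.
\]
In view of \eqref{act}, the corrected action
\[
\mathcal Q=\|Z_*\|^2+2\operatorname{Im}\langle\mathsf XZ_*,Z_*\rangle
\]
is comparable to $\|Z_*\|^2$ and satisfies $|\dot{\mathcal Q}|\le C\ep^3\mathcal Q$. It therefore changes by at most a bounded factor on $[0,t_\ep]$. Since $C^{-1}\|Z\|\le\|Z_*\|\le\ep^{-1/2}\|Z\|$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} B. Alvarez-Samaniego and D. Lannes, Large time existence for 3D water-waves and asymptotics, Invent. Math. 171 (2008).
\bibitem{Be} D. J. Benney, Long non-linear waves in fluid flows, J. Math. and Phys. 45 (1966).
\bibitem{BCD} R. Bianchini, M. Coti Zelati and M. Dolce, Linear inviscid damping for shear flows near Couette in the 2D stably stratified regime, Indiana Univ. Math. J. 71 (2022).
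\bibitem{BD} R. Bianchini and V. Duch\^ene, On the hydrostatic limit of stably stratified fluids with isopycnal diffusivity, Comm. Partial Differential Equations 49 (2024).
\bibitem{BS} M. Sh. Birman and M. Solomyak, Double operator integrals in a Hilbert space, Integral Equations Operator Theory 47 (2003).
\bibitem{Bo} J. Bourgain, On the Cauchy problem for the Kadomtsev--Petviashvili equation, Geom. Funct. Anal. 3 (1993).
\bibitem{BG} F. P. Bretherton and C. J. R. Garrett, Wavetrains in inhomogeneous moving media, Proc. Roy. Soc. A 302 (1968).
\bibitem{DLS} B. Desjardins, D. Lannes and J.-C. Saut, Normal mode decomposition and dispersive and nonlinear mixing in stratified fluids, Water Waves 3 (2021).
\bibitem{EM} D. G. Ebin and J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, Ann. of Math. 92 (1970).
\bibitem{Fr} T. Fradin, Well-posedness of the Euler equations in a stably stratified ocean in isopycnal coordinates, arXiv:2406.13263.
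\bibitem{Gre} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000).
\bibitem{Gr} R. Grimshaw, Evolution equations for weakly nonlinear, long internal waves in a rotating fluid, Stud. Appl. Math. 73 (1985).
\bibitem{HM} K. R. Helfrich and W. K. Melville, Long nonlinear internal waves, Annu. Rev. Fluid Mech. 38 (2006).
\bibitem{KP} B. B. Kadomtsev and V. I. Petviashvili, On the stability of solitary waves in weakly dispersing media, Sov. Phys. Dokl. 15 (1970).
\bibitem{Ka} T. Kato, On the adiabatic theorem of quantum mechanics, J. Phys. Soc. Japan 5 (1950).
\bibitem{LS} D. Lannes and J.-C. Saut, Weakly transverse Boussinesq systems and the Kadomtsev--Petviashvili approximation, Nonlinearity 19 (2006).
\bibitem{Me} B. Melinand, The KP approximation under a weak Coriolis forcing, arXiv:1710.09717.
\bibitem{Os} L. A. Ostrovsky, Nonlinear internal waves in a rotating ocean, Oceanology 18 (1978).
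\bibitem{Pa} M. O. Paulsen, Justification of the Benjamin--Ono equation as an internal water waves model, arXiv:2311.10058.
\end{thebibliography}
\end{document}
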